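\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Reff}{R_{\mathrm{eff}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Power-law correction to chemical distance\\ for the critical cable Gaussian free field}
\author{Claude}
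\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the sign clusters of the Gaussian free field on the cable graph of $\Z^d$
for $d=3,4,5$. We prove that there is a $\xi>0$ such that, with high probability, all
pairs of connected vertices in a box of radius $N$ are within chemical distance
$N^{2-\xi}$. The same bound holds for distance and resistance across such a box in
the incipient infinite cluster. In $d=4,5$ this is the first improvement by a power
on the diffusive bound $N^2$.\\
\emph{Key-words:} chemical distance; Gaussian free field; loop soup; electrical resistance\\
\emph{MSC 2020:} 60K35 (Primary) 60G60, 82B43, 60K50 (Secondary)
\end{abstract}

\section{Introduction}

Let $\varphi$ be the Gaussian free field on the cable graph of $\Z^d$, $d\ge3$, and call
an edge \emph{open} if $\varphi$ has no zero on it. This is a critical percolation model,
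whose clusters are those of the loop soup of intensity $1/2$ \cite{L16}. The
\emph{chemical distance} $D(x,y)$ is the number of edges in a shortest open path from
$x$ to $y$. We write $|x|$ for the supremum norm, $\Lambda_N=\{x\in\Z^d:|x|\le N\}$ and
$\partial\Lambda_N=\{x\in\Z^d:|x|=N\}$.

Werner \cite{W25} showed that conditioning on $x\conn y$ essentially amounts to adding
a random walk path from $x$ to $y$ to an unconditioned configuration. Hence $D(x,y)$ is
typically at most of order $|x-y|^2$. In the other direction, Cai and Ding \cite{CD25}
showed that for $d\ne6$ a connection from $0$ to $\partial\Lambda_N$ has of order
$N^{\min\{d/2-1,\,2\}}$ pivotal edges. So the exponent $2$ is sharp for $d>6$. This
leaves open whether it is still sharp for $d=4,5$, where the walk has too few
self-intersections to be shortened by a power. We prove that it is not.

\begin{theorem}\label{thm:distance}
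Let $d\in\{3,4,5\}$. There exist $\xi,c>0$ and $C<\infty$, depending only on $d$, such
that the following hold for all $N\ge1$.
\begin{itemize}
\item[(i)] With probability at least $1-CN^{-c}$, all $x,y\in\Lambda_N$ with $x\conn y$
satisfy $D(x,y)\le N^{2-\xi}$.
\item[(ii)] If $|x|=N$, then $\bP\big(D(0,x)>N^{2-\xi}\,\big|\,0\conn x\big)\le CN^{-c}$.
\item[(iii)] If $E=\{0\conn\partial\Lambda_N\}$, or $E=\{0\conn x\}$ with $|x|\ge N$, then
\[ \bP\big(D(0,\partial\Lambda_N)>N^{2-\xi}\,\big|\,E\big)\le Ce^{-N^c}. \]
\end{itemize}
\end{theorem}

We place this in context. Many \emph{extrinsic} exponents of the model are known exactly,
including those of the one-arm probability and the cluster volume; see
\cite{DPR23,CD24a,CD24b}, and see \cite{CD26,DPR26} for recent work on scaling limits
and fractal dimension below six dimensions. The \emph{intrinsic} geometry is well
understood in high dimensions. There Ganguly and Nam \cite{GN24} proved the
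Alexander--Orbach conjecture, and further estimates for all $d>6$ are in \cite{GJ24}.

Below six dimensions, the best upper bounds on $D$ that we know of come from shortening
the random walk path within its own trace. For a walk of $n$ steps, the distance between
the endpoints is of order $n$ in $d=5$ \cite{C09}, and is $n(\log n)^{-1/2+o(1)}$ in
$d=4$; see \cite{SW26} and the references there. In $d=3$, loop-erasure already lowers
the exponent from $2$ to at most $5/3$ \cite{La99}. Our proof covers $d=3$ at no extra
cost, but it is in $d=4,5$ that the exponent bound is new. The closest analogue for
Bernoulli percolation is the theorem of Damron, Hanson and Sosoe \cite{DHS21}, that the
shortest crossing of a critical planar box is shorter than the lowest crossing by a power.

Here are two consequences. Let $\bP_\infty$ be the law of the incipient infinite cluster,
that is, the weak limit of $\bP(\,\cdot\,|\,0\conn x)$ as $|x|\to\infty$ \cite{CD24b,W25}.
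Let $T_N$ be the quenched expected time for simple random walk on the cluster, started
at $0$, to reach $\partial\Lambda_N$.

\begin{corollary}\label{cor:walk}
Let $d\in\{3,4,5\}$.
\begin{itemize}
\item[(i)] For all $r\ge1$ we have $\E\,\#\{x:D(0,x)\le r\}\ge c\,r^{1+\xi/2}$.
\item[(ii)] With $\bP_\infty$-probability at least $1-CN^{-c}$ we have
\[ \Reff(0\conn\partial\Lambda_N)\le N^{2-\xi}
   \qquad\text{and}\qquad T_N\le 2d\,N^{d/2+3-\xi/2}. \]
\end{itemize}
\end{corollary}

Part (i) shows that the linear bound on the expected volume of intrinsic balls, which
underlies the mean-field analysis in \cite{KN09,GN24}, fails by a power in every
dimension $3\le d\le5$.

Our method comes from the work of J\'arai and Nachmias \cite{JN14} and J\'arai and
Mata L\'opez \cite{JM20} on the resistance of branching random walk, and we take two
ideas from there. The first is an induction over scales, in which an alternative route
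appears on each scale and its cost is bounded by the induction hypothesis itself. The
second, from \cite[Section 3]{JM20}, is to bound the probability of such a route from
below by conditioning on one connection and counting the additional ones.

In our setting the random walk path plays the role of the backbone, and the clusters
that it touches replace the side trees. Conditioning on one connection through a cluster
produces another random walk path, to which the induction hypothesis applies. Two
changes are needed. For distances there is no parallel law, so the new route must be
strictly shorter than the stretch it bypasses. Also, clusters are not independent, so we
localize the loop soup and run the induction in $L^2$.

\subsection{The model}

From now on $d\in\{3,4,5\}$. Constants $c,C\in(0,\infty)$ depend only on $d$ and may
change from line to line. Let $S$ be simple random walk on $\Z^d$, started at $0$ unless
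stated otherwise. Write $p_t$ for its transition probabilities, $G=\sum_tp_t$, and $G_U$
for the Green function of the walk killed on leaving $U\subset\Z^d$.

The cable graph is obtained by replacing each edge by an interval. For $U\subset\Z^d$,
let $\widetilde U$ consist of $U$ and the interiors of the edges with an endpoint in $U$.
Let $\varphi^U$ be the Gaussian free field on $\widetilde U$ with zero boundary values,
normalized to have covariance $G_U$ on $U$, and put $\varphi=\varphi^{\Z^d}$. Let $\cL$ be
the Brownian loop soup of intensity $1/2$ on the cable graph, independent of $S$.
We use the following results of Lupu \cite{L16}:
\begin{itemize}
\item the occupation field of the loops contained in $\widetilde U$ has the law of
$(\varphi^U)^2/2$;
\item given $|\varphi^U|$, the signs of $\varphi^U$ on the components of
$\{\varphi^U\ne0\}$ are independent and uniform.
\end{itemize}
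We realize all the fields $|\varphi^U|$ from $\cL$ in this way. Let $\omega_U$ be the set
of edges on which $|\varphi^U|$ is everywhere positive, and $\omega=\omega_{\Z^d}$.
Then $\omega_U$ is increasing in $U$. Moreover, if $U_1,U_2,\dots$ are at pairwise distance
at least $2$, then $\omega_{U_1},\omega_{U_2},\dots$ are independent.

We also use Lupu's formula \cite{L16},
\begin{equation}\label{e:two-point}
\bP(x\conn y)=\frac2\pi\arcsin\frac{G(x,y)}{G(0,0)}\asymp G(x,y)\asymp(1+|x-y|)^{2-d},
\end{equation}
and the crossing bound of Cai and Ding \cite[Theorem 1.2]{CD24a}: for $d\in\{3,4,5\}$,
\begin{equation}\label{e:crossing}
\bP(\Lambda_n\conn\partial\Lambda_N)\le C(n/N)^{d/2-1},\qquad 1\le n\le N.
\end{equation}

\subsection{Conditioning on a connection}

For $u,v\in U$ put
\[ w^U_{uv}=|\varphi^U_u\varphi^U_v|\,\one\{u\conn v\text{ in }\omega_U\}. \]
Let $W^U_{uv}$ be the measure on nearest-neighbour paths from $u$ to $v$ in $U$ that
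gives mass $(2d)^{-t}$ to each path of $t$ steps. Its total mass is $G_U(u,v)$. We omit
the superscript when $U=\Z^d$. We write $|\gamma|$ for the number of steps of a path
$\gamma$, and $A^+$ for the set of vertices within distance $1$ of a set or path $A$.

The next lemma is a weighted form of the description of connections in \cite{W25}.
This form follows directly from Dynkin's isomorphism.

\begin{lemma}\label{lem:tilt}
There is a measure $\bQ^U_{uv}$ carrying a field $|\varphi^U|$, a path $\gamma$ and a loop
soup $\cL'$ with the following properties. Here $\omega_U$ is defined from $|\varphi^U|$,
and $\omega'_U\subset\omega'$ are defined from $\cL'$.
\begin{itemize}
\item[(a)] The distribution of $|\varphi^U|$ is its distribution under $w^U_{uv}\,d\bP$.
The distribution of $(\gamma,\cL')$ is the product of $W^U_{uv}$ and the law of $\cL$.
\item[(b)] $\omega_U$ contains $\omega'_U$ and all edges of $\gamma$.
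\item[(c)] If two vertices are connected in $\omega_U$ but not in $\omega'_U$, then each
of them is connected to $\gamma^+$ in $\omega'_U$.
\end{itemize}
\end{lemma}

\begin{proof}
By the independence of the signs,
$\E[\varphi^U_u\varphi^U_v\,|\,|\varphi^U|]=w^U_{uv}$. Dynkin's isomorphism
\cite[Section 8.1]{MR06} for Brownian motion on $\widetilde U$ states that, for bounded
measurable $F$,
\[ \E\big[\varphi^U_u\varphi^U_v\,F\big(\tfrac12(\varphi^U)^2\big)\big]
   =\int\E\big[F\big(\tfrac12(\varphi^U)^2+L^{\tilde\gamma}\big)\big]\,
    \widetilde W(d\tilde\gamma). \]
Here $\widetilde W$ is the measure of mass $G_U(u,v)$ on Brownian paths from $u$ to $v$
in $\widetilde U$, and $L^{\tilde\gamma}$ is the local time field of $\tilde\gamma$. The
vertices visited by $\tilde\gamma$, with consecutive repetitions erased, form a path
$\gamma$ with distribution $W^U_{uv}$.

Take $\cL'$ independent of $\tilde\gamma$, and define $\frac12(\varphi^U)^2$ as the sum of
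$L^{\tilde\gamma}$ and the occupation field of the loops of $\cL'$ in $\widetilde U$.
This gives (a). The local time is positive on the edges of $\gamma$, which gives (b).
It vanishes on edges with no endpoint on $\gamma$, so every edge of
$\omega_U\setminus\omega'_U$ has both endpoints in $\gamma^+$. Applying this to the first
and last such edge of a connecting path gives (c).
\end{proof}

The weight in (a) is easily removed.

\begin{lemma}\label{lem:weight}
For all $u,v\in U$ we have $\E[(w^U_{uv})^2]\le CG(u,v)$. For $u\ne v$ and any event
$A$ determined by $\omega$ we have
\begin{equation}\label{e:unweight}
\bP(A\,|\,u\conn v)\le C\left(\frac{\bQ_{uv}(A)}{G(u,v)}\right)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The case $u=v$ of the first claim is clear, so let $u\ne v$. The covariance matrix of
$(\varphi^U_u,\varphi^U_v)$ has determinant $G_U(u,u)\,G_{U\setminus\{u\}}(v,v)\ge1$.
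Hence the off-diagonal entry of its inverse is $-\kappa$, with $0\le\kappa\le G(u,v)$.
Computing the conditional mean of the sign of $\varphi^U_u\varphi^U_v$ in two ways gives
\[ \bP\big(u\conn v\text{ in }\omega_U\,\big|\,|\varphi^U_u|,|\varphi^U_v|\big)
   =\tanh\big(\kappa|\varphi^U_u\varphi^U_v|\big)\le G(u,v)\,|\varphi^U_u\varphi^U_v|. \]
The first claim follows, since the Gaussian moments are bounded. Splitting according to
whether $|\varphi_u\varphi_v|>\varepsilon$, we also get
$\bP(A,\,u\conn v)\le\varepsilon^{-1}\bQ_{uv}(A)+\varepsilon G(u,v)$. Now optimize over
$\varepsilon$ and use \eqref{e:two-point}.
\end{proof}

\subsection{A localized distance}

Let $\pi=(\pi_0,\dots,\pi_k)$ be a nearest-neighbour path, and let $U(\pi)$ be the set of
vertices within distance $\sqrt k$ of $\pi$. Let $H(\pi)$ be the graph formed by
$\omega_{U(\pi)}$ and the edges of $\pi$. Writing $D_H$ for graph distance in $H$, define
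\[ X(\pi)=\max_{0\le s,t\le k}D_{H(\pi)}(\pi_s,\pi_t). \]
Clearly $X(\pi)\le k$, and $H(\pi')\subset H(\pi)$ whenever $\pi'$ is a segment of $\pi$.
Everything will be deduced from the following estimate.

\begin{theorem}\label{thm:main}
There exists $\eta\in(0,1/2)$ such that for all $n\ge1$ we have
\[ \bP\big(X(S[0,n])>n^{1-\eta}\big)\le Ce^{-n^c}. \]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:distance} assuming Theorem \ref{thm:main}]
We take $\xi=\eta/2$, and put $n=N^{2+\eta}$ and $L=N^{2-\eta}$, so that
$N\le L$ and $n^{1-\eta}\le L$. The event $X(S[0,t])>L$ is impossible for $t\le L$.
Theorem \ref{thm:main} and the confinement estimate \eqref{e:confine} below therefore give
\begin{equation}\label{e:sum}
\sum_{t\le n}\bP\big(X(S[0,t])>L\big)
 +\max_{u\in\Lambda_N}\sum_{t>n}\bP_u\big(S[0,t]\subset\Lambda_N\big)\le Ce^{-N^c}.
\end{equation}
By Lemma \ref{lem:tilt}(b), under $\bQ_{uv}$ the chemical distance between the endpoints
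of a segment $\pi$ of $\gamma$ is at most $X(\pi)$, computed from $\cL'$.

(i) Let $u,v\in\Lambda_N$ be distinct. Under $\bQ_{uv}$, if the cluster of $u$ is
contained in $\Lambda_N$ then so is $\gamma$. By \eqref{e:sum}, the event that this
cluster is contained in $\Lambda_N$ and $D(u,v)>L$ has $\bQ_{uv}$-measure at most
$Ce^{-N^c}$. Apply \eqref{e:unweight} and sum over $u,v$. This shows that, with probability
at least $1-Ce^{-N^c}$, every cluster contained in $\Lambda_N$ has intrinsic diameter at
most $N^{2-\eta}$.

We use this with $N'=\lfloor N^{1+\eta/4}\rfloor$ in place of $N$. By \eqref{e:crossing},
except with probability $CN^{-\eta/8}$, all clusters meeting $\Lambda_N$ are contained in
$\Lambda_{N'}$. Since $(1+\eta/4)(2-\eta)\le2-\xi$, the claim follows.

(ii) By \eqref{e:sum} and \eqref{e:heat},
\[ \bQ_{0x}\big(D(0,x)>L\big)\le Ce^{-N^c}+\sum_{t>n}p_t(0,x)\le CN^{-\eta/2}\,G(0,x), \]
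and we conclude by \eqref{e:unweight}.

(iii) Let $|x|\ge N$. Decomposing $\gamma$ at its first visit to $\partial\Lambda_N$ and
using \eqref{e:sum}, we get
\[ \bQ_{0x}\big(D(0,\partial\Lambda_N)>L\big)
   \le Ce^{-N^c}\max_{z\in\partial\Lambda_N}G(z,x)\le Ce^{-N^c}N^{d-2}\,G(0,x). \]
By \eqref{e:unweight}, and after decreasing $c$, this proves the claim for
$E=\{0\conn x\}$. The event $\{0\conn\partial\Lambda_N\}$ is the union of at most
$CN^{d-1}$ such events, so the claim holds for it too.
\end{proof}

\subsection{What remains open}

We do not show that a chemical distance exponent exists, and our $\xi$ is not explicit.
The best lower bound known to us is $\max\{1,d/2-1\}$, which comes from the Euclidean
distance and from pivotal edges. Thus in $d=5$ the exponent, if it exists, lies in
$[3/2,2)$. Our bound on resistance is inherited from the bound on distance. We do not
decide whether the two exponents differ, nor whether the spectral dimension differs from $4/3$.

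\subsection{Random walk estimates}

We use the following standard bounds \cite{LL10,B17}:
\begin{align}
p_t(x,y)&\le Ct^{-d/2}, && t\ge1,\label{e:heat}\\
\bP_x(S\text{ visits }y+\Lambda_s)&\le C\big(s/|x-y|\big)^{d-2}, && 1\le s\le|x-y|,
  \label{e:hit}\\
\bP_x(S[0,t]\subset\Lambda_N)&\le Ce^{-ct/N^2}, && t\ge0.\label{e:confine}
\end{align}
In the other direction, let $n$ be large, $u,v\in\Lambda_{\sqrt n/4}$, and let
$t\in(n/8,n/4]$ have the parity of $\|u-v\|_1$. Then
\begin{equation}\label{e:lower}
\bP\big(S[0,n]\subset\Lambda_{\sqrt n/4}\big)\ge c,\qquad
\bP_u\big(S_t=v,\ S[0,t]\subset\Lambda_{\sqrt n/2}\big)\ge cn^{-d/2}.
\end{equation}
From \eqref{e:heat} we get, using Jensen's inequality for the second bound,
\begin{equation}\label{e:green}
\E\,G(0,S_t)=\sum_{s\ge t}p_s(0,0)\le C(1+t)^{1-d/2},\qquad
\E(1+|S_t|)^{1-d/2}\le C(1+t)^{-(d-2)/4}.
\end{equation}

\begin{lemma}\label{lem:touch}
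Let $A\subset\Z^d$ be a random set independent of $\omega$, let $y\in\Z^d$, and let
$r,C_1\ge1$. Suppose that $\bP(\dist(y,A)\le s)\le C_1(s/r)^{d-2}$ for $1\le s\le r$.
Then $\bP(y\conn A^+)\le CC_1r^{1-d/2}$. In particular,
\begin{equation}\label{e:touch}
\bP_x\big(y\conn S[0,\infty)^+\big)\le C(1+|x-y|)^{1-d/2}.
\end{equation}
\end{lemma}

\begin{proof}
Given $A$, the probability is at most $C(1+\dist(y,A))^{1-d/2}$ by \eqref{e:crossing}.
Splitting dyadically according to the distance, its expectation is at most
\[ Cr^{1-d/2}+CC_1\sum_{j\ge0:\,2^j\le r}(2^j/r)^{d-2}\,2^{-j(d/2-1)}\le CC_1r^{1-d/2}. \]
The last statement follows from \eqref{e:hit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:walk}]
(i) Sum \eqref{e:two-point} over $|x|\le r^{1/(2-\xi)}$ and use
Theorem \ref{thm:distance}(ii). This gives the lower bound $cr^{2/(2-\xi)}$, and
$2/(2-\xi)\ge1+\xi/2$.

(ii) The events in question depend only on the edges in $\Lambda_N$, so it suffices to
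work under $\bP(\,\cdot\,|\,0\conn x)$ with $|x|\ge4N$. Resistance is at most graph
distance, so the first bound follows from Theorem \ref{thm:distance}(iii).

Let $V_N$ be the number of $y\in\Lambda_N$ with $y\conn0$. Under $\bQ_{0x}$, each such $y$
is connected to $\gamma^+$ in $\omega'$, by Lemma \ref{lem:tilt}(c). We have
$G(z,x)\le CG(0,x)$ for $z\in\Lambda_{2N}$. Hence, by \eqref{e:hit},
Lemma \ref{lem:touch} applies to $\gamma$ under $W_{0x}/G(0,x)$, with $r=|y|\vee1$.
Summing over $y$ gives $\int V_N\,d\bQ_{0x}\le CN^{d/2+1}G(0,x)$. By Markov's inequality
and \eqref{e:unweight}, we have $V_N\le N^{d/2+1+\xi/2}$ except with conditional
probability $CN^{-\xi/4}$. Finally, $T_N\le2d\,V_N\,\Reff(0\conn\partial\Lambda_N)$ by
the commute time identity.
\end{proof}

\section{Induction Scheme}

The quantity to be controlled inductively is
\[ b(k)=\big(\E\,X(S[0,k])^2\big)^{1/2},\qquad k\ge1. \]
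Note that $b(1)=1$ and $b(k)\ge1$. Given $k$, we cut the walk into \emph{blocks} of $k$
steps, and write
\[ X_l=X\big(S[(l-1)k,lk]\big),\qquad l\ge1. \]
By translation invariance, each $X_l$ has $L^2$-norm $b(k)$.

Let $m\ge32$ be a multiple of $8$, and put $n=mk$. Following the walk through its $m$
blocks gives $b(n)\le m\,b(k)$. Our aim is to improve this by a constant factor. Put
\[ U=\Lambda_{\sqrt n},\qquad I=(n/8,n/4]\cap\Z,\qquad J=(3n/4,7n/8]\cap\Z, \]
and observe that $U\subset U(S[0,n])$.

\begin{definition}
A pair $(i,j)\in I\times J$ is a \emph{shortcut} if $S_i,S_j\in U$ and
\[ D_{\omega_U}(S_i,S_j)\le\tfrac3{10}\,m\,b(k). \]
Let $\cS=\cS(k,m)$ be the event that a shortcut exists.
\end{definition}

A shortcut bypasses at least $m/2$ blocks. The next two theorems are proved in
Sections \ref{sec:shortcuts} and \ref{sec:blocks}, respectively. The proof of the second
does not use the first.

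\begin{theorem}[Shortcuts exist]\label{thm:shortcuts}
There exist $q>0$ and $m_0<\infty$, depending only on $d$, such that
$\bP(\cS(k,m))\ge q$ for all $k\ge1$ and all multiples $m\ge m_0$ of $8$.
\end{theorem}

\begin{theorem}[Analysis of blocks]\label{thm:blocks}
For all $k,h\ge1$ we have
\[ \Var(X_1+\dots+X_h)\le C\,b(k)^2\,h^{3/2}. \]
\end{theorem}

\section{Existence of Shortcuts}\label{sec:shortcuts}

Throughout this section $b=b(k)$ and
\[ Z=n^{3-d/2}. \]
This is the order of the expected number of connected pairs $(S_i,S_j)$. No constant
depends on $k$, $m$, or the parameter $K\ge1$ introduced next.

\subsection{Good pairs}

For $(i,j)\in I\times J$, let $w_{ij}=w^U_{S_iS_j}$ if $S_i,S_j\in U$, and $w_{ij}=0$
otherwise. Let $\cN$ be the number of $(i,j)\in I\times J$ such that $S_i,S_j\in U$ and
$S_i\conn S_j$ in $\omega_U$.

\begin{definition}
We say that $(i,j)$ is \emph{$K$-good} if:
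\begin{itemize}
\item[(1)] $(i,j)$ is a shortcut;
\item[(2)] $w_{ij}\le K$;
\item[(3)] $\cN\le2K^2Z$.
\end{itemize}
\end{definition}

Every $K$-good pair is counted in $\cN$. Therefore
\begin{equation}\label{e:pointwise}
\sum_{(i,j)\in I\times J}w_{ij}\,\one\{(i,j)\text{ is $K$-good}\}\le2K^3Z\,\one_{\cS}.
\end{equation}

We define a measure $\bQ$ as follows. Choose $(i,j)$ according to counting measure on
$I\times J$, and choose $S$ according to its law, restricted to $\{S_i,S_j\in U\}$.
Then choose $(|\varphi^U|,\gamma,\cL')$ according to $\bQ^U_{S_iS_j}$. Conditions (1)--(3)
depend only on $i$, $j$, $S$ and $|\varphi^U|$. So taking expectations in
\eqref{e:pointwise} and using Lemma \ref{lem:tilt}(a) gives
\begin{equation}\label{e:size-bias}
\bP(\cS)\ge\frac{\bQ\big((i,j)\text{ is $K$-good}\big)}{2K^3Z}.
\end{equation}
We will work on the events
\[ \cT=\{n/8<|\gamma|\le n/4\},\qquad \cR=\cT\cap\{\gamma\subset\Lambda_{\sqrt n/2}\}. \]

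\begin{lemma}\label{lem:mass}
There is $c_0>0$ such that $\bQ(\cR)\ge c_0Z$ for all sufficiently large $m$. Moreover,
$\bQ(\text{\rm(2) fails})\le CZ/K$.
\end{lemma}

\begin{lemma}\label{lem:short}
We have $\bQ(\cR\cap\{\text{\rm(1) fails}\})\le CZm^{-1/2}$.
\end{lemma}

\begin{lemma}\label{lem:extra}
We have $\bQ(\cT\cap\{\text{\rm(3) fails}\})\le CZ/K$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:shortcuts} assuming Lemmas \ref{lem:mass}--\ref{lem:extra}]
The three lemmas give
\[ \bQ\big((i,j)\text{ is $K$-good}\big)\ge\big(c_0-CK^{-1}-Cm^{-1/2}\big)Z. \]
Choose $K$ and $m_0$, depending only on $d$, so that the right hand side is at least
$c_0Z/2$ for $m\ge m_0$. By \eqref{e:size-bias} we may take $q=c_0/(4K^3)$.
\end{proof}

\subsection{Lower bound on the first moment}

\begin{proof}[Proof of Lemma \ref{lem:mass}]
By \eqref{e:lower}, with probability at least $c$ all the points $S_i,S_j$ lie in
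$\Lambda_{\sqrt n/4}$. For $u,v$ in this box, summing the second bound of \eqref{e:lower}
over $t$ gives $W^U_{uv}(\cR)\ge cn^{1-d/2}$. There are $(n/8)^2$ pairs $(i,j)$, and the
first claim follows.

For the second claim, note that $j-i\ge n/2$ on $I\times J$. By \eqref{e:green},
\begin{equation}\label{e:sumG}
\sum_{(i,j)\in I\times J}\E\,G(S_i,S_j)\le CZ.
\end{equation}
Hence Lemma \ref{lem:weight} gives
\[ \bQ(w_{ij}>K)=\sum_{i,j}\E\big[w_{ij}\one\{w_{ij}>K\}\big]
   \le\frac1K\sum_{i,j}\E\,w_{ij}^2\le\frac{CZ}K. \qedhere \]
\end{proof}

The next proof is where the previous scale enters: the connecting path $\gamma$ is itself
made of random walk blocks.

\begin{proof}[Proof of Lemma \ref{lem:short}]
Fix $i,j$ and $S$, and fix the length $t\in(n/8,n/4]$ of $\gamma$. Let
$h=\lceil t/(2k)\rceil$. Since $m$ is a multiple of $8$ and $m\ge32$, we have
\[ h\le m/8,\qquad t/2\le hk\le3t/4. \]
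Let $\Sigma_1$ be the sum of $X(\pi)$ over the first $h$ blocks $\pi$ of $\gamma$,
computed from $\cL'$. Let $\Sigma_2$ be the corresponding sum for the reversal of
$\gamma$. These two stretches together cover $\gamma$.

On $\cR$, each of these blocks satisfies $U(\pi)\subset\Lambda_{\sqrt n/2+\sqrt k}\subset U$.
By Lemma \ref{lem:tilt}(b), the graphs $H(\pi)$ are then subgraphs of $\omega_U$, and so
\[ D_{\omega_U}(S_i,S_j)\le\Sigma_1+\Sigma_2. \]
If (1) fails, one of the two sums exceeds $\frac3{20}mb$.

For an unconstrained walk, $X_1+\dots+X_h$ has mean at most $mb/8$. By
Theorem \ref{thm:blocks} and Chebyshev's inequality, it exceeds $\frac3{20}mb$ with
probability at most $Cm^{-1/2}$. After the first $hk$ steps, $\gamma$ must reach $S_j$ in
$t-hk\ge n/32$ further steps, which contributes a factor $Cn^{-d/2}$ by \eqref{e:heat}.
Thus
\[ \bQ^U_{S_iS_j}\big(|\gamma|=t,\ \Sigma_1>\tfrac3{20}mb\big)\le Cm^{-1/2}n^{-d/2}. \]
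The same bound holds for $\Sigma_2$ by reversibility. Summing over the at most $n^3$
choices of $(i,j,t)$ proves the lemma.
\end{proof}

\subsection{Upper bound on the number of extra connections}

\begin{proof}[Proof of Lemma \ref{lem:extra}]
Define the following counts in terms of the configuration $\omega'$ on all of $\Z^d$:
\begin{align*}
\cN'&=\#\{(i',j')\in I\times J:S_{i'}\conn S_{j'}\text{ in }\omega'\},\\
\cN_I&=\#\{i'\in I:S_{i'}\conn\gamma^+\text{ in }\omega'\},\\
\cN_J&=\#\{j'\in J:S_{j'}\conn\gamma^+\text{ in }\omega'\}.
\end{align*}
By Lemma \ref{lem:tilt}(c), we have $\cN\le\cN'+\cN_I\,\cN_J$. If (3) fails, then
$\cN'>KZ$, or $\cN_I>K\sqrt Z$, or $\cN_J>K\sqrt Z$. By Markov's inequality it therefore
suffices to show that
\begin{equation}\label{e:three}
\int_{\cT}\cN'\,d\bQ\le CZ^2,\qquad
\int_{\cT}\cN_I\,d\bQ\le CZ^{3/2},\qquad
\int_{\cT}\cN_J\,d\bQ\le CZ^{3/2}.
\end{equation}
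In these upper bounds we may drop the restrictions that $S_i$, $S_j$ and $\gamma$ lie in $U$.

For any $u,v$, we have $W_{uv}(\cT)\le Cn^{1-d/2}$ by \eqref{e:heat}. The variable $\cN'$
does not involve $\gamma$, and its mean is at most $CZ$ by \eqref{e:two-point} and
\eqref{e:sumG}. Summing over $(i,j)$ gives the first bound in \eqref{e:three}.

For the second bound, fix $i,i'\in I$, $j\in J$ and $t\in(n/8,n/4]$. Let $S'$ be a walk
started at $S_i$, with increments independent of $S$ and $\omega'$. The contribution of
these indices, with $|\gamma|=t$, is at most
\begin{equation}\label{e:theta}
\bP\big(S'_t=S_j,\ \ S_{i'}\conn S'[0,\infty)^+\text{ in }\omega'\big).
\end{equation}
The second event in \eqref{e:theta} is determined by $S[0,n/4]$, $S'$ and $\omega'$.
Given these, $S_j-S_{n/4}$ is the position of an independent walk after at least $n/2$
steps. So the first event has conditional probability at most $Cn^{-d/2}$. By
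\eqref{e:touch} and \eqref{e:green}, the expression \eqref{e:theta} is thus at most
\[ Cn^{-d/2}\,\E\big(1+|S_i-S_{i'}|\big)^{1-d/2}\le Cn^{-d/2}\,(1+|i-i'|)^{-(d-2)/4}. \]
Since $d<6$, we have $(d-2)/4<1$, and hence
\[ \sum_{i'\in I}(1+|i-i'|)^{-(d-2)/4}\le Cn^{3/2-d/4}=C\sqrt Z. \]
Summing also over $(i,j,t)$ gives the second bound in \eqref{e:three}.

The third bound follows in the same way after reversing $\gamma$ and $S[0,n]$. This is
allowed because the restrictions involving $U$ have been dropped and the law of
$\omega'$ is translation invariant.
\end{proof}

\section{Analysis of Blocks}\label{sec:blocks}

\begin{proof}[Proof of Theorem \ref{thm:blocks}]
Write $b=b(k)$ and
\[ g_l=\E[X_l\,|\,S],\qquad \sigma_l=\E[X_l^2\,|\,S]^{1/2},\qquad
   \rho_l=k^{-1/2}\max_{0\le s\le k}\big|S_{(l-1)k+s}-S_{(l-1)k}\big|. \]
By translation invariance of $\cL$, these are functions of the increments of $S$ in the
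$l$-th block. Hence the triples $(g_l,\sigma_l,\rho_l)$ are i.i.d. We have
$\E\sigma_l^2=b^2$ and $\E\rho_l^2\le C$. Decomposing the variance,
\begin{equation}\label{e:var}
\Var\Big(\sum_{l\le h}X_l\Big)=\sum_{l\le h}\Var(g_l)
  +\sum_{l,l'\le h}\E\,\Cov(X_l,X_{l'}\,|\,S).
\end{equation}
The first sum is at most $hb^2$. The terms of the second sum with $|l-l'|\le1$
contribute at most $3hb^2$.

Let $l'\ge l+2$. The conditional covariance is at most $\sigma_l\sigma_{l'}$. It vanishes
when the sets $U(\cdot)$ of the two blocks are at distance at least $2$, and so it
vanishes unless
\[ \big|S_{(l'-1)k}-S_{lk}\big|\le(2\rho_l+\rho_{l'}+3)\sqrt k. \]
The left hand side is the displacement of the walk over $(l'-l-1)k$ steps, and is
independent of the increments in the two blocks. By \eqref{e:heat} we have
$\bP(|S_t|\le R)\le\min\{1,C(R/\sqrt t)^d\}\le CR/\sqrt t$ for $R\ge1$. Therefore
\[ \E\,\Cov(X_l,X_{l'}\,|\,S)
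   \le\frac{C}{\sqrt{l'-l-1}}\,\E\big[\sigma_l\sigma_{l'}(1+\rho_l+\rho_{l'})\big]
   \le\frac{Cb^2}{\sqrt{l'-l-1}}. \]
In the last step we used independence and $\E[\sigma_l\rho_l]\le Cb$, which follows from
the Cauchy--Schwarz inequality. Summing over $l,l'$ in \eqref{e:var} gives the theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We first run the induction in $L^2$, and then improve the tail.

\begin{lemma}\label{lem:step}
There is an $m$, depending only on $d$, such that
\[ b(mk)\le(1-q/20)\,m\,b(k)\qquad\text{for all }k\ge1. \]
\end{lemma}

\begin{proof}
Let $m\ge m_0\vee32$ be a multiple of $8$, and write $n=mk$, $b=b(k)$ and $H=H(S[0,n])$.
Divide $[0,n]$ into eight equal intervals. For $a=1,\dots,8$, let $Y_a$ be the sum of the
$X_l$ over the $m/8$ blocks in the $a$-th interval, and put
\[ \Delta=\sum_{a=1}^8\big(Y_a-mb/8\big)_+. \]
Since $\E Y_a\le mb/8$, Theorem \ref{thm:blocks} gives $\|\Delta\|_2\le Cb\,m^{3/4}$.

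Suppose that $s\le t$ lie in the intervals numbered $a\le a'$. The graph $H$ contains the
graphs $H(\cdot)$ of all the blocks, so
\[ D_H(S_s,S_t)\le Y_a+\dots+Y_{a'}. \]
This is always at most $mb+\Delta$. It is at most $\frac78mb+\Delta$ unless $a=1$ and $a'=8$.

Consider this remaining case, and suppose that $\cS$ occurs, with a shortcut $(i,j)$.
Then $i$ is in the second interval and $j$ is in the seventh. As $\omega_U\subset H$,
\[ D_H(S_s,S_t)\le Y_1+Y_2+\tfrac3{10}mb+Y_7+Y_8\le\tfrac45mb+\Delta. \]
We have shown that
\[ X(S[0,n])\le mb\big(1-\tfrac18\one_{\cS}\big)+\Delta. \]
Taking $L^2$-norms and using Theorem \ref{thm:shortcuts}, we get
\[ b(n)\le mb\,\Big(\sqrt{1-\tfrac{15}{64}q}+Cm^{-1/4}\Big)
       \le mb\,\big(1-q/10+Cm^{-1/4}\big). \]
Since $q$ and $C$ do not depend on $m$, it remains to take $m$ large.
\end{proof}

Fix this $m$, and define $\eta_0\in(0,1)$ by $m^{-\eta_0}=1-q/20$. Starting from $b(1)=1$,
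Lemma \ref{lem:step} gives by induction that
\begin{equation}\label{e:power}
b(k)\le k^{1-\eta_0}\qquad\text{whenever $k$ is a power of $m$.}
\end{equation}

Now let $n$ be arbitrary. Let $k$ be the largest power of $m$ with $k\le n^{1/10}$, so
that $k\ge cn^{1/10}$, and put $h=\lfloor n/k\rfloor$. We have
\begin{equation}\label{e:split}
X(S[0,n])\le k+\sum_{l\le h}g_l+\sum_{l\le h}(X_l-g_l),
\end{equation}
where $g_l=\E[X_l\,|\,S]$ as before. The $g_l$ are i.i.d.\ with values in $[0,k]$, and
their mean is at most $k^{1-\eta_0}$ by \eqref{e:power}. Hoeffding's inequality gives
\begin{equation}\label{e:means}
\bP\Big(\sum_{l\le h}g_l>nk^{-\eta_0}+n/k\Big)\le e^{-2n/k^3}.
\end{equation}

To handle the last sum in \eqref{e:split}, say that two blocks \emph{conflict} if their
starting points are within distance $5k$. The set $U(\cdot)$ of a block lies within
distance $2k$ of its starting point. So, given $S$, the variables $X_l$ of any family of
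pairwise non-conflicting blocks are independent.

The expected number of visits of the walk to a box of radius $5k$ is at most $Ck^2$, from
any starting point. By the Markov property, this number exceeds $k^3$ with probability at
most $Ce^{-ck}$. Hence, except with probability $Cne^{-ck}$, every block conflicts with
fewer than $k^3$ later blocks. On this event, colouring the blocks greedily in reverse
order splits them into at most $k^3$ classes without conflicts.

Given $S$, Hoeffding's inequality shows that the sum of $X_l-g_l$ over one class exceeds
$n/k^4$ with probability at most $e^{-2n/k^9}$. Therefore
\begin{equation}\label{e:fluct}
\bP\Big(\sum_{l\le h}(X_l-g_l)>n/k\Big)\le Cne^{-ck}+k^3e^{-2n/k^9}.
\end{equation}

Combining \eqref{e:split}, \eqref{e:means} and \eqref{e:fluct}, we find that
\[ X(S[0,n])\le k+nk^{-\eta_0}+2n/k\le Cn^{1-\eta_0/10} \]
except with probability $Ce^{-n^c}$. Theorem \ref{thm:main} follows with
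$\eta=\eta_0/20$, after increasing $C$ to cover small $n$. \qed

\end{document}
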